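\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}

\title{Classification of cohomological field theories\\ at non-semisimple points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Givental--Teleman classification to non-semisimple cohomological
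field theories whose quantum product has reduced discriminant. Such a theory is
determined in all genera, up to the Givental group, by its F-manifold and the
metric at the origin. Conversely, every such pair whose spectral cover is regular
in codimension two comes from a theory. As corollaries we identify all theories
with smooth spectral cover, and we construct theories of pure degree from the
exceptional Legendrian varieties.
\end{abstract}

The subject of this paper is the higher genus part of a cohomological field theory
at a point where its Frobenius manifold is not semisimple. On the semisimple locus
the higher genus potentials are given by formulas in canonical coordinates, due to
Dubrovin and Zhang \cite{DZ}, to Givental \cite{G2}, and in genus 2 also to Liu
\cite{L}. The terms of these formulas have poles along the caustic. Yet the
invariants of interest are often Taylor coefficients at a point of the caustic, as
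in the FJRW theory of a simple singularity \cite{FJR}. Dubrovin, Liu and Zhang
\cite{DLZ} isolated the part of the genus-2 potential which needs canonical
coordinates. Liu and Wang \cite{LW} proved that this part, the genus-2 G-function,
is zero for $ADE$ singularities. A more basic question stands behind these results:
which theories exist at a non-semisimple point, and what tells them apart?

At a semisimple point the answer is Teleman's theorem \cite{T1}. Orbits of the
Givental group correspond to semisimple Frobenius algebras. The problem of
understanding the degenerations of this picture was raised in \cite{T2}. We show
that, for a large class of degenerations, the Frobenius algebra should be replaced
by the F-manifold.

Let $\Omega$ be a cohomological field theory with unit on an $N$-dimensional space
$V$ with metric $\eta$. Its genus-0 invariants define a product $\circ$ on the
module $B$ of vector fields over $A=\C[[t^1,\dots,t^N]]$. If we keep this product
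and forget the flat coordinates, we get a formal {\it F-manifold} $M_\Omega$
\cite{HM}. Its {\bf spectral cover} is $\Spec B$, and its {\bf discriminant} is
\[
 \delta=\det\big(\Tr(\pa_a\circ\pa_b)\big)\in A .
\]
The theory is semisimple when $\delta(0)\neq0$. We call $\delta$ {\it reduced} if
it is nonzero and has no repeated factor. This holds exactly when the spectral
cover is normal (Lemma~\ref{lem:fold}). It allows the algebra $V$ to be very
degenerate. For instance, it holds for the miniversal unfolding of every isolated
hypersurface singularity.

By a {\it pair} $(M,\eta)$ we mean a formal F-manifold together with a
nondegenerate invariant symmetric form on the algebra $T_0M$. Two theories are
{\it Givental equivalent} if one is isomorphic to the transform of the other by an
$R$-matrix. No homogeneity or convergence is assumed. Our main result is
\begin{thm}\label{thm:main}
\begin{itemize}
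\item[(i)] Let $\Omega$ be a theory with reduced discriminant. A theory $\Omega'$
is Givental equivalent to $\Omega$ if and only if the pairs $(M_\Omega,\eta)$ and
$(M_{\Omega'},\eta')$ are isomorphic.
\item[(ii)] Every pair whose spectral cover is regular in codimension two is the
pair of some theory.
\end{itemize}
\end{thm}
So the theories whose spectral cover is regular in codimension two are classified,
up to the Givental group, by the pairs with the same property.

The base of the miniversal unfolding of an isolated hypersurface singularity $f$
is an F-manifold with smooth spectral cover. By Theorem~\ref{thm:main}, each
invariant metric $\eta$ on the Jacobian algebra of $f$ determines a theory
$\Omega_{f,\eta}$ up to Givental equivalence.
\begin{cor}\label{cor:smooth}
A theory with smooth spectral cover is Givental equivalent to a direct sum of
theories $\Omega_{f,\eta}$, one for each local factor of its Frobenius algebra.
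If $f$ is of $ADE$ type, the summand is an FJRW theory up to a change of the
dilaton shift.
\end{cor}
For example, suppose that $V=\C[x]/(x^{r-1})$ with $r\ge3$, and that
\begin{equation}\label{eq:4pt}
 \int_{\Mbar_{0,4}}\Omega_{0,4}(x,x,x^{r-2},x^{r-2})\neq0 .
\end{equation}
Then in all genera $\Omega$ is obtained from Witten's $r$-spin class by a change
of the dilaton shift and an $R$-matrix. The corollary also applies to the
Gromov--Witten theory of the isotropic Grassmannians $IG(2,2n)$, whose spectral
cover is smooth by \cite{CMPS}.

Singular spectral covers give theories of a different kind.
\begin{cor}\label{cor:leg}
Let $X\subset\mathbb{P}^{2d-1}$, $d\ge3$, be a smooth nondegenerate Legendrian
variety. Assume that its homogeneous coordinate ring is Gorenstein, with canonical
module generated in degree $i$, and put $\hat c=(d-i)/2$. Let $Q$ be the
coordinate ring of the intersection of the cone over $X$ with a general Lagrangian
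subspace, where linear forms have weight $1/2$. Then $Q$ is the Frobenius algebra
of a generically semisimple theory in which $\Omega_{g,n}(v_1,\dots,v_n)$ is a
tautological class of complex degree
\[
 (g-1)\hat c+\wt(v_1)+\dots+\wt(v_n).
\]
This theory is not Givental equivalent to any $\Omega_{f,\eta}$.
\end{cor}
The subadjoint varieties of $D_4,F_4,E_6,E_7,E_8$ (cf.\ \cite{LM}) satisfy the
hypotheses. They give five analogues of Witten's class:
\[
\begin{array}{c|ccccc}
 X&(\mathbb{P}^1)^3&LG(3,6)&Gr(3,6)&OG(6,12)&E_7/P_7\\ \hline
 \text{rank}&6&16&42&286&13110\\
 \hat c&1&3/2&2&3&5
\end{array}
\]

The closest earlier results are those of Milanov and Janda. Milanov \cite{M} proved
that Givental's potential of an isolated singularity extends across the caustic.
He compared it with the $A_2$ theory in codimension one and applied Hartogs'
theorem. Janda \cite{J} made such a comparison for generically semisimple theories
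near a general point of the discriminant, in order to study tautological
relations. Lemma~\ref{lem:reg} below uses their idea. The description of
F-manifolds by Lagrangian spectral covers is due to Hertling \cite{H} and builds on
\cite{G1}. Our main tool is a formal version of the Brieskorn lattice
\cite{S}, \cite{B}, which may be viewed as a quantization of the spectral cover
(cf.\ \cite{DS}). Its extension over a locus of codimension three is an elementary
relative of \cite{KV}. The new points are that the lattice of a theory is
determined by its F-manifold, and that it can be built on a singular spectral
cover. They give a classification at points of any codimension in the caustic.

Section~\ref{sec:prel} fixes notation and attaches a lattice to a theory.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and the corollaries in
Section~\ref{sec:cor}. Section~\ref{sec:rem} returns to the genus-2 G-function and
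states what is left open. Two computations are placed in the appendices.

\section{Preliminaries}\label{sec:prel}

All theories have a flat unit $\one$ and take values in the even cohomology of
$\Mbar_{g,n}$. We write $\pi$ for the map forgetting the last marked point. The
Givental group consists of the series $R\in1+z\End(V)[[z]]$ with
$R(-z)^*R(z)=1$. It acts on theories by $\Omega\mapsto R.\Omega$
\cite[Section 2]{PPZ}. We use Teleman's theorem in the following form
(\cite{T1}, see also \cite{P}): {\it a semisimple theory with degree zero part
$\omega$ equals $R.\omega$ for a unique $R$.}

Let $\fm$ be the maximal ideal of $A$ and $K$ its fraction field. The shifted
theory $\Omega^t$ is the theory over $A$ determined by $\Omega^0=\Omega$ and
\begin{equation}\label{eq:shift}
 \pa_a\Omega^t_{g,n}(v_1,\dots,v_n)=\pi_*\Omega^t_{g,n+1}(v_1,\dots,v_n,\pa_a).
\end{equation}
Its three-point function in genus 0 defines the product of $M_\Omega$.

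Let $B=\bigoplus_aA\,\pa_a$ carry a commutative associative $A$-bilinear product
with unit, and assume $\delta\neq0$. We write $p_a$ for $\pa_a$ regarded as an
element of the ring $B$, and $B_{\cO}=B\otimes_A\cO$. The algebra $B_K$ is \'etale
over $K$, so the derivations $\pa_a$ extend uniquely to it. The product defines an
F-manifold exactly when
\begin{equation}\label{eq:closed}
 \pa_ap_b=\pa_bp_a\qquad\text{in }B_K,
\end{equation}
that is, when $\sum_ap_a\,dt^a$ is closed (cf.\ \cite[Chapter 3]{H}). Only
F-manifolds with $\delta\ne0$ will occur, and \eqref{eq:closed} can be taken as
their definition.

Fix a pair $(M,\eta)$ and put $V=B/\fm B$. Lift $\eta$ to a perfect invariant form
on $B$. It can be written as
\[
 \eta(f,f')=\Tr(ff'/\Delta),
\]
where $\Delta\in B$ generates the different of $B$ over $A$. Another lift replaces
$\Delta$ by $w^2\Delta$ with $w\in1+\fm B$. On $\cS=B_K[[z]]$ define
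\[
 \nabla_a=\pa_a-\frac{\pa_a\Delta}{2\Delta},\qquad D_a=p_a-z\nabla_a,\qquad
 (s,s')=\eta\big(s(z),s'(-z)\big).
\]
The $D_a$ commute by \eqref{eq:closed}, and
\begin{equation}\label{eq:pairing}
 (D_as,s')-(s,D_as')=-z\,\pa_a(s,s').
\end{equation}

Let $\cO$ be $A$ or a localization of $A$. A {\bf lattice} over $\cO$ is a
submodule $\cH\subset\cS$ with two properties:
\begin{itemize}
\item $\cH$ is free over $\cO[[z]]$, on elements whose constant terms form a basis
of $B_\cO$;
\item $D_a\cH\subset\cH$ for all $a$.
\end{itemize}
This notion does not depend on the coordinates $t^a$. For a prime $\fp$ of height
one, let $\cO_\fp$ be the completed strict henselization of $A_\fp$. The $\pa_a$
extend to it. We also allow $\cO=\cO_\fp$, and then $K$ is replaced by its fraction
field.

We now recall Givental's formula. Let $P\in\Hom(V_K,B_K)[[z]]$ be an
{\it isometry}, meaning that $P(-z)^*P(z)=1$. Let $\zeta\in\cS$ have invertible
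constant term $\zeta_0$, and write $\log(\zeta/\zeta_0)=\sum_{k\ge1}\ell_kz^k$. Put
\begin{equation}\label{eq:vertex}
 \omega^\zeta_{g,n}(f_1,\dots,f_n)=\Tr\Big(f_1\cdots f_n\,\Delta^{g-1}\,
 \zeta_0^{\,2-2g-n}\exp\Big(-\sum_{k\ge1}\ell_k\kappa_k\Big)\Big).
\end{equation}
Define $\Theta(P,\zeta)_{g,n}(v_1,\dots,v_n)$ as the sum over stable graphs
$\Gamma$, with weights $1/|{\rm Aut}\,\Gamma|$, of the classes obtained by placing
$\omega^\zeta$ at the vertices, $P(\psi_j)v_j$ on the legs, and
\[
 E(\psi',\psi'')=\frac{1-P(\psi')P(\psi'')^*}{\psi'+\psi''}
\]
on the edges. Here $\eta$ identifies endomorphisms with bivectors. These classes
are tautological and have coefficients in $K$. They have the following properties.
\begin{itemize}
\item[(P1)] For $w\in B_K^\times$, replacing $(\Delta,P,\zeta)$ by
$(w^2\Delta,wP,w\zeta)$ does not change $\Theta$. Multiplication by $w$ intertwines
the corresponding operators $D_a$ and pairings.
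\item[(P2)] If $G$ is an isometry of $V_K[[z]]$, then $\Theta(PG,\zeta)$ is the
analogous graph sum built from $G$, with $\Theta(P,\zeta)$ at the vertices.
\item[(P3)] $\Theta(P,P\one)$ is a theory with unit $\one$. For $G$ in the Givental
group, $\Theta(PG,PG\one)=G^{-1}.\Theta(P,P\one)$.
\end{itemize}
Property (P1) is immediate. After using it to arrange $\zeta_0=1$, and identifying
$V_K$ with $B_K$ by $P_0$, the theory $\Theta(P,P\one)$ becomes $P^{-1}.\omega$.
Properties (P2) and (P3) are the group laws of \cite[Section 2]{PPZ}.

A {\it variation} $(\dot P,\dot\zeta)$ of the data, with $B_K$ and $\Delta$ fixed,
induces a first order variation of $\Theta$. The next lemma is a form of the
standard compatibility of Givental's formula with shifts. We prove it in
Appendix~\ref{sec:var}.
\begin{lem}\label{lem:var}
Let $v\in V_K[[z]]$. Let $m$ be multiplication by $P_0v_0/\zeta_0$, and put
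$C=P_0^{-1}mP_0$. Then $\pi_*\Theta(P,\zeta)_{g,n+1}(\dots,v(\psi_{n+1}))$ is the
variation of $\Theta(P,\zeta)_{g,n}$ under
\[
 \dot P=\frac{mP-PC}{z},\qquad \dot\zeta=\frac{m\zeta-Pv}{z}.
\]
\end{lem}

Over $\overline K$, let $e_i$ be the idempotents of $B_K$ and $\Delta_i$ the
components of $\Delta$. The orthonormal vectors $\sqrt{\Delta_i}\,e_i$ are killed
by the $\nabla_a$. In this basis $\Theta$ is a universal function of the entries of
$P$ and $\zeta$. Hence
\begin{equation}\label{eq:der}
 \pa_a\Theta(P,\zeta)\ \text{ is the variation under }\
 (\dot P,\dot\zeta)=(\nabla_aP,\nabla_a\zeta),
\end{equation}
where $(\nabla_aP)v=\nabla_a(Pv)$ for $v\in V$.

A {\bf frame} of a lattice $\cH$ over $\cO$ is an isometry $P$ which maps
$V_\cO[[z]]$ onto $\cH$. When $\cO=A$ we also require that $P_0$ induce the identity
of $V$ modulo $\fm$.

\begin{lem}\label{lem:tel}
Let $\Omega$ be a theory with $\delta\neq0$, and give $B$ its flat metric. Then
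$\Omega^t=\Theta(P,P\one)$, where $P$ is a frame of a lattice over $A$.
\end{lem}
{\bf Proof}: The field $\overline K$ is abstractly isomorphic to $\C$, so Teleman's
theorem applies to $\Omega^t$ over $\overline K$. It gives
$\Omega^t=\Theta(P,P\one)$, where $P_0$ is the identification $V_A=B$ by flat
vector fields. By uniqueness and Galois descent, $P$ has coefficients in $K$. Let
$C_a\in\End(V_A)$ be multiplication by $\pa_a$. By \eqref{eq:shift}, \eqref{eq:der}
and Lemma~\ref{lem:var}, the isometric variation
\[
 \dot P=\nabla_aP-(p_aP-PC_a)/z,\qquad\dot\zeta=\dot P\one
\]
does not change $\Theta$ to first order. We claim that $\dot P=0$.

The rows of $P_0$, in the orthonormal basis above, are orthonormal multiples of the
characters of the semisimple algebra defined by $\Theta_{0,3}$. Hence
$\dot P_0=0$. Next fix $k$ and take $g$ large, so that the $\kappa$ and $\psi$
classes on $\mathcal{M}_{g,2}$ satisfy no relation in degree $k$ \cite{Lo}. As in
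\cite{MOPPZ}, the coefficient of $\psi_1^k$ in the restriction of
$\Theta_{g,2}(v,v')$ is $\Tr(P_kv\cdot P_0v'\cdot\Delta^{g-1}\zeta_0^{-2g})$. So
$\dot P_k=0$.

The claim says that $D_a(Pv)=PC_av$ for $v\in V$. Thus $P(V_A[[z]])$ is a lattice.
$\Box$

\section{Proof of the main theorem}\label{sec:main}

We show that a normal spectral cover carries at most one lattice, and that it
carries one if it is regular in codimension two. We then show that the graph sums
attached to a lattice have no poles. The theorem follows by setting $t=0$.

We will use the following remark. If $\varpi\in A$ is a prime element, then some
$\pa_a\varpi$ is not divisible by $\varpi$, because some partial derivative has
smaller order at the origin.

\subsection{The spectral cover in codimension one}

\begin{lem}\label{lem:fold}
The ring $B$ is normal if and only if $\delta$ is reduced. In that case, for
$\cO=\cO_\fp$, either $B_\cO=\cO^N$ or
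\[
 B_\cO=\cO[x]/(x^2-\tau/3)\times\cO^{N-2},
\]
where $\tau$ is a uniformizer of $\cO$ and the first component of $p_a$ is
$\sigma_a+x\,\pa_a\tau$ with $\sigma_a\in\cO$.
\end{lem}
{\bf Proof}: Over a discrete valuation ring, the discriminants of an order and of
its normalization differ by the square of the index. So if $\delta$ is reduced,
then $B$ is regular in codimension one. Being free over $A$, it is
Cohen--Macaulay, and hence normal.

Conversely, let $B$ be normal and $\fp=(\varpi)$. Then
$B_\cO=\prod_j\cO[\varpi^{1/e_j}]$. Write $B_\cO=B^+\oplus B^-$, where
$B^+=\prod_j\cO$ and $B^-$ is the sum of the modules $\varpi^\nu\cO$, $0<\nu<1$,
occurring in the factors. The rank of $B^-$ is $\sum_j(e_j-1)$, which is the order
of $\delta$ along $\fp$. The derivations respect this decomposition after inverting
$\varpi$. So the components $p_a^-$ satisfy \eqref{eq:closed}.

We may assume that $\pa_1\varpi$ is a unit. We have
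\begin{equation}\label{eq:frac}
 \pa_a(\varpi^{\mu}f)=\mu\,\varpi^{\mu-1}f\,\pa_a\varpi+\varpi^{\mu}\pa_af .
\end{equation}
Therefore $\pa_1$ is injective on $B^-[1/\varpi]$, and by completeness it maps
$\varpi B^-$ onto $B^-$. Choose $u\in\varpi B^-$ with $\pa_1u=p_1^-$. Then
$\pa_1(\pa_au-p_a^-)=0$, so $\pa_au=p_a^-$ for all $a$. By \eqref{eq:frac}, the
$p_a^-$ are multiples of a single element modulo $\varpi B^-$. But they generate
$B^-$. Hence $\sum_j(e_j-1)\le1$, and $\delta$ is reduced.

If the sum is $1$, then $u$ is $\varpi^{3/2}$ times a unit. Take
$\tau=(27u^2/4)^{1/3}$ and $x=3u/(2\tau)$. Then $x^2=\tau/3$ and
$\pa_au=x\,\pa_a\tau$. $\Box$

\subsection{Uniqueness of the lattice}

\begin{lem}\label{lem:unique}
If $B$ is normal, there is at most one lattice over $\cO$.
\end{lem}
{\bf Proof}: Choose bases of two lattices with the same constant terms. Let
$G\in1+z\End(B_K)[[z]]$ be the transition matrix. We must show that its
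coefficients are regular, that is, lie in $\End(B_\cO)$. Since $\cO$ is normal, we
may assume that it is a discrete valuation ring.

Suppose that $G$ is not regular. After changing the second basis, we can write
\[
 G=1+z^kr+z^{k+1}r'+\cdots,\qquad k\ge1,
\]
with $r$ not regular. In the first basis,
$D_a=p_a+z(\Gamma_a-\pa_a)+O(z^2)$, and all matrices in this expansion are regular.
The same holds for $G^{-1}D_aG$.

The coefficient of $z^k$ shows that $[p_a,r]$ is regular. The $p_a$ span $B$, so
$r(f)-f\,r(1)\in B_\cO$ for all $f\in B_\cO$. After changing the second basis
again, we may therefore assume that $r$ is multiplication by an element
$b\in B_K$ which is not in $B_\cO$.

The coefficient of $z^{k+1}$ now shows that
\[
 [p_a,r']+[\Gamma_a,r]-\pa_ar
\]
is regular, where $\pa_ar$ is the entrywise derivative. (For $k=1$ there is a
further term $-r[p_a,r]$, which is zero.) Multiply by $f\in B_\cO$ and take the
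trace. The two commutators contribute nothing, since $f$ commutes with $p_a$ and
$r$. We obtain
\[
 \Tr(f\,\pa_ab)\in\cO\qquad\text{for all }f\in B_\cO .
\]
So $\pa_ab$ lies in the inverse different. At a prime of $B_\cO$ with ramification
index $e$, it has a pole of order at most $e-1$. On the other hand, $b$ has a pole
of order $n\ge1$ at some prime. If $\pa_a\varpi$ is a unit, then by
\eqref{eq:frac} $\pa_ab$ has a pole of order $n+e$ there. This is a contradiction.
$\Box$

\begin{rem}\label{rem:frame}
If $B$ is normal, a lattice $\cH$ over $A$ has a frame. Indeed, by
\eqref{eq:pairing} the dual of $\cH$ is again a lattice, so it equals $\cH$. Choose
an isomorphism $P':V_A[[z]]\to\cH$ inducing the identity of $V$. The operator
$G=P'(-z)^*P'(z)$ has coefficients in $A$ and is congruent to $1$ modulo $(\fm,z)$.
Then $P'G^{-1/2}$ is a frame.
\end{rem}

\subsection{Existence of the lattice}

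\begin{lem}\label{lem:exist}
If $B$ is regular in codimension two, there is a lattice over $A$.
\end{lem}
{\bf Proof}: Let $U\subset\Spec A$ be the complement of the image of the singular
locus of $\Spec B$. Its complement has codimension at least three, so
\[
 H^0(U,\cO_U)=A,\qquad H^1(U,\cO_U)=0 .
\]
By Lemma~\ref{lem:phase} in Appendix~\ref{sec:phase}, $U$ is covered by open sets
$\Spec A[1/h]$ over which lattices exist. By Lemma~\ref{lem:unique} these lattices
agree on overlaps. Their images in $\cS/z^k\cS$ therefore glue to vector bundles
$\cH_k$ on $U$, with $\cH_1=B|_U$ and exact sequences
\[
 0\longrightarrow B|_U\xrightarrow{\ z^k\ }\cH_{k+1}\longrightarrow\cH_k
 \longrightarrow0 .
\]
Since $B$ is free over $A$, every global section of $\cH_k$ lifts to $\cH_{k+1}$. So
a basis of $B$ lifts to elements $s_1,\dots,s_N\in\cS$ which form a basis of each
local lattice. The coefficients of $D_as_j$ in this basis are regular on $U$, so
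they lie in $A[[z]]$. Thus the $s_j$ span a lattice over $A$. $\Box$

\subsection{Cancellation of the poles}

We call $\zeta\in\cH$ a {\it generator} if $\zeta_0$ is a unit of $B_\cO$.

\begin{lem}\label{lem:indep}
Let $\cH$ be a lattice over $\cO$. If $\Theta(P,\zeta)$ has coefficients in $\cO$
for one frame and one generator, then it does for all of them. If in addition
$\cO=A$, its value at $t=0$ depends only on $P$ and $\zeta$ modulo $\fm\cH$.
\end{lem}
{\bf Proof}: Two frames differ by an isometry $G$ of $V_\cO[[z]]$. So the statements
about $P$ follow from (P2).

Let $\zeta$ and $\zeta-\chi$ be generators, with $\Theta(P,\zeta)$ defined over
$\cO$. Put $\Theta_s=\Theta(P,\zeta-s\chi)$ and $v=zP^{-1}\chi\in V_\cO[[z]]$.
Lemma~\ref{lem:var}, with $m=0$, gives
\[
 \frac{d}{ds}\Theta_s=\pi_*\Theta_s(\dots,v(\psi)).
\]
By induction on the order, for all $g$ and $n$ at once, the Taylor coefficients of
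$\Theta_s$ at $s=0$ are defined over $\cO$. Let $\nu(s)\in\cO[s]$ be the norm of
$\zeta_0-s\chi_0$. By \eqref{eq:vertex}, for fixed $(g,n)$ and large $l$ the class
$\nu(s)^l\Theta_s$ is a polynomial in $s$. Its coefficients are defined over $\cO$,
and $\nu(1)$ is a unit. Hence $\Theta_1$ is defined over $\cO$.

If $\cO=A$ and $\chi\in\fm\cH$, then the Taylor coefficients of positive order of
$\Theta_s$ and of $\nu(s)$ vanish modulo $\fm$. So $\Theta_1\equiv\Theta_0$ modulo
$\fm$. $\Box$

\begin{lem}\label{lem:reg}
Let $B$ be normal and let $\cH$ be a lattice over $A$. Then $\Theta(P,\zeta)$ has
coefficients in $A$ for every frame $P$ and generator $\zeta$.
\end{lem}
{\bf Proof}: Since $A$ is normal, it suffices to show that the coefficients lie in
$\cO=\cO_\fp$ for each prime $\fp$ of height one. By Lemmas~\ref{lem:unique}
and~\ref{lem:indep}, it is enough to exhibit one lattice over $\cO$, with one frame
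and one generator, for which this holds. Units of $B_\cO$ are squares. So by (P1)
we may use any generator $\Delta$ of the different. We treat the factors in
Lemma~\ref{lem:fold} separately and take the direct sum.

On a factor $\cO$ take $\Delta=1$, the lattice $\cO[[z]]$, and $P=\zeta=1$. Then
$\Theta$ is the trivial theory.

For the factor of rank two we use Witten's 3-spin class. It is a theory with
potential $\sigma^2\tau/2+\tau^4/72$, and its shift depends only on $\tau$
\cite{PPZ}. Its algebra is $\C[[\sigma,\tau]][x]/(x^2-\tau/3)$, with
$p_\sigma=1$, $p_\tau=x$ and $\Delta=2x$. By Lemma~\ref{lem:tel}, the shifted
theory is $\Theta(P,P\one)$ with $D_\tau(Pv)=PC_\tau v$. By uniqueness, $P$ is
independent of $\sigma$, with coefficients in $\C((\tau))$.

Substitute for $\tau$ the uniformizer in Lemma~\ref{lem:fold}. The chain rule gives
\[
 D_a(Pv)=P\big(\sigma_a+(\pa_a\tau)\,C_\tau\big)v .
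\]
So $P$ is a frame of a lattice over $\cO$. The classes $\Theta(P,P\one)$ are power
series in $\tau$, and hence are defined over $\cO$. $\Box$

\subsection{Recovering the F-manifold}

Let $B$ be normal and let $P$ be a frame of a lattice $\cH$ over $A$. By
Lemma~\ref{lem:reg} and (P3),
\[
 \Omega_P=\Theta(P,P\one)\big|_{t=0}
\]
is a theory on $(V,\eta)$. By Lemma~\ref{lem:indep} it depends only on $P$ modulo
$\fm\cH$. The next proof follows the usual construction of a primitive form by
Birkhoff factorization \cite{B}.

\begin{lem}\label{lem:recover}
The pair of $\Omega_P$ is isomorphic to $(M,\eta)$.
\end{lem}
{\bf Proof}: Write $D_a(Pv)=P\,\cC_av$ with $\cC_a\in\End(V)[[t,z]]$. As the $D_a$
commute, there is a unique $S\in\End(V)((z))[[t]]$ with
\[
 z\,\pa_aS=\cC_aS,\qquad S|_{t=0}=1 .
\]
By \eqref{eq:pairing} we have $\cC_a(-z)^*=\cC_a(z)$, so $S(-z)^*S(z)=1$. By
induction on the degree in $t$, there is a unique factorization $S=GS_-$ with
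\[
 G\in1+\fm\End(V)[[t,z]],\qquad S_-\in1+z^{-1}\End(V)[z^{-1}][[t]].
\]
Uniqueness implies that $G$ is an isometry. In the frame $PG$ the matrix $\cC_a$ is
replaced by
\[
 C_a=G^{-1}(\cC_aG-z\,\pa_aG)=z\,(\pa_aS_-)S_-^{-1}.
\]
The first expression has no negative powers of $z$ and the second has no positive
powers. So $C_a$ is independent of $z$. Since $\Omega_{PG}=\Omega_P$, we may assume
from now on that $D_a(Pv)=PC_av$.

Commutativity of the $D_a$ gives $\pa_aC_b=\pa_bC_a$. Hence there is a formal map
$t':M\to V$ with $t'(0)=0$ and $\pa_at'=C_a\one$. Its differential at the origin is
the identity, so it is a system of coordinates.

Apply Lemma~\ref{lem:var} with $\zeta=P\one$ and $v=C_a\one$. Since
$p_aP_0=P_0C_a$, we have $m=p_a$ and $C=C_a$. The resulting variation is
$(\nabla_aP,\nabla_a\zeta)$. By \eqref{eq:der},
\[
 \pa_a\Theta(P,P\one)=\pi_*\Theta(P,P\one)(\dots,\pa_at').
\]
This is \eqref{eq:shift} in the coordinates $t'$. So $\Theta(P,P\one)$ is the
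shifted theory $\Omega_P^{t'}$.

Its product satisfies $P_0(v\circ v')=P_0v\cdot P_0v'/\zeta_0$. The differential of
$t'$ is the map $f\mapsto P_0^{-1}(f\zeta_0)$ from $B$ to $V_A$, which is therefore
an isomorphism of algebras. Thus $t'$ is an isomorphism of pairs. $\Box$

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:main}}:
Part (ii) follows from Lemma~\ref{lem:exist}, Remark~\ref{rem:frame} and
Lemma~\ref{lem:recover}.

For part (i), note that $B$ is normal by Lemma~\ref{lem:fold}. By
Lemma~\ref{lem:tel}, $\Omega=\Omega_P$ for a frame $P$ of a lattice $\cH$. By (P3),
\begin{equation}\label{eq:act}
 R.\Omega_P=\Omega_{PR^{-1}}
\end{equation}
for every $R$ in the Givental group. So $R.\Omega$ has the same pair as $\Omega$,
by Lemma~\ref{lem:recover}.

Conversely, suppose that the pairs of $\Omega$ and $\Omega'$ are isomorphic, and
identify them. The two flat metrics are lifts of $\eta$, so $\Delta'=w^2\Delta$
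with $w\in1+\fm B$. By Lemma~\ref{lem:tel} and (P1), $\Omega'=\Omega_{P'}$, where
$P'$ is a frame of a lattice for $\Delta$. By Lemma~\ref{lem:unique} this lattice
is $\cH$. Hence $P'=PG$ for an isometry $G$ of $V_A[[z]]$, and $R=G^{-1}|_{t=0}$
lies in the Givental group. The frames $P'$ and $PR^{-1}$ agree modulo $\fm\cH$. So
$\Omega'=R.\Omega$ by \eqref{eq:act}. $\Box$

\section{Proofs of the corollaries}\label{sec:cor}

We first explain the change of dilaton shift. Let $\Omega=\Omega_P$ have reduced
discriminant, and let $q\in V$ be invertible. Put
\[
 \Omega^{[q]}=\Theta(P,Pq)\big|_{t=0}.
\]
By the proof of Lemma~\ref{lem:indep}, this is the translation of $\Omega$ by
$z(\one-q)$, summed as a rational function of $q$. Apply (P1) with $w=(P_0q)^{-1}$,
and precompose the frame with multiplication by $q$. Lemma~\ref{lem:recover} then
shows that the pair of $\Omega^{[q]}$ is $(M_\Omega,\eta(q^2\,\cdot\,,\cdot))$. Every
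invariant metric on $V$ has this form. So by Theorem~\ref{thm:main}, the theories
with F-manifold $M_\Omega$ are, up to isomorphism, exactly the $R.\Omega^{[q]}$.

\medskip
\noindent{\bf Proof of Corollary~\ref{cor:smooth}}:
An F-manifold with smooth spectral cover is a product of bases of miniversal
unfoldings. This is proved in \cite[Chapter 5]{H} for analytic germs, and we recall
the argument in the formal case.

Choose $y=t+cp$ as in Appendix~\ref{sec:phase}, so that the $y^a$ are formal
coordinates on each component of $\Spec B$. The form $\sum p_a\,dy^a$ is closed,
hence equal to some $d\varphi$. The function $\Phi(y,t)$ in \eqref{eq:phase} has
critical scheme $\Spec B$, and $\pa\Phi/\pa t^a$ restricts to $p_a$. Let $f_j$ be
the germs of $\Phi(y,0)$ at the closed points. Their Jacobian algebras are the local
factors of $V$. The $p_a$ form a basis of $V$, so $\Phi$ is a miniversal unfolding
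of the collection $(f_j)$. By finite determinacy the $f_j$ may be taken to be
polynomials. By uniqueness of miniversal unfoldings, $M_\Omega$ is the product of
the F-manifolds of the $f_j$.

The metric splits over the local factors. So $\Omega$ has the same pair as
$\bigoplus_j\Omega_{f_j,\eta_j}$, and Theorem~\ref{thm:main}(i) applies. Finally,
the Frobenius manifold of each $ADE$ singularity is that of an FJRW theory
(see \cite{FJR} and \cite[Section 1]{DLZ}). The last assertion follows from the
description of $\Omega^{[q]}$ above. $\Box$

\begin{rem}
Let $V=\C[x]/(x^{r-1})$. Then $B=A[x]/(x^{r-1}-\sum_{j<r-1}a_jx^j)$ with
$a_j\in\fm$, and $B$ is regular if $a_0\notin\fm^2$. Modulo $\fm^2$, pairing the
power $x^{\circ(r-1)}$ with $x^{r-2}$ gives $a_0\,\eta(\one,x^{r-2})$. The
derivative of this pairing at $t=0$ in the direction $x$ is the integral in
\eqref{eq:4pt}. So \eqref{eq:4pt} implies that the spectral cover is smooth, and
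the singularity is $A_{r-1}$.
\end{rem}

\noindent{\bf Proof of Corollary~\ref{cor:leg}}:
Let $Y\subset\C^{2d}$ be the cone over $X$. It is Lagrangian and is singular only
at the origin. By Kleiman's theorem, a general Lagrangian subspace meets $Y$ only
at the origin. Choose linear Darboux coordinates $x^a,p_a$ in which this subspace is
$\{x=0\}$. Then $Q=\C[Y]/(x)$ is a graded Gorenstein algebra of dimension $\deg X$,
with socle in weight $\hat c$. The $p_a$ are independent in $Q$ because $X$ is
nondegenerate. Complete them to a basis by homogeneous polynomials $\phi_j(p)$.

We unfold $Y$ as in \cite{G1}. Introduce one variable $s^j$ for each $\phi_j$, and
let $B$ be the completion of $\C[Y][s]$ at the origin. Put
\[
 t^a=x^a-\sum_js^j\,\frac{\pa\phi_j}{\pa p_a},\qquad A=\C[[t,s]].
\]
The ring $B$ is Cohen--Macaulay of the same dimension as $A$, and $B/\fm B=Q$. So it
is free over $A$ on the $p_a$ and $\phi_j$. Identify these elements with
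$\pa/\pa t^a$ and $\pa/\pa s^j$. The form
\[
 \sum_ap_a\,dt^a+\sum_j\phi_j\,ds^j=\sum_ap_a\,dx^a+
 d\sum_js^j\Big(\phi_j-\sum_ap_a\frac{\pa\phi_j}{\pa p_a}\Big)
\]
is closed. So $B$ is an F-manifold. Its singular locus has codimension $d\ge3$, and
it has a lattice $\cH$ by Lemma~\ref{lem:exist}.

Give $s^j$ weight $1-\wt(\phi_j)$ and $z$ weight $1$. Define the metric by the
$A$-linear functional which takes the coefficient of the basis element in the
socle. Then $\Delta$ has weight $\hat c$, and the operators $D_a$ are homogeneous.
Let a root of unity $\epsilon$ act on weight $k$ by $\epsilon^{2k}$. This action
carries lattices to lattices, so it preserves $\cH$ by Lemma~\ref{lem:unique}.

The group of roots of unity is an abelian torsion group, so it acts diagonalizably
on each space $\cH/(\fm,z^k)\cH$. Hence a homogeneous basis of $Q$ has a homogeneous
lift to $\cH/\fm\cH$. Extend this lift to $\cH$ and apply
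Remark~\ref{rem:frame}. We obtain a frame $P$ which is homogeneous modulo
$\fm\cH$.

In the graph sum, the vertices and edges together contribute weight
$(g-1)\hat c$, and each unit of cohomological degree contributes weight $-1$. Since
$\Omega_P$ depends only on $P$ modulo $\fm\cH$, the degree $k$ part of
$\Omega_P(v_1,\dots,v_n)$ is unchanged on multiplication by $\epsilon^{2l}$, where
$l=(g-1)\hat c+\sum\wt(v_j)-k$. This holds for all $\epsilon$, so this part vanishes
unless $l=0$. The classes are tautological because the graph sums are. The last
assertion follows from Theorem~\ref{thm:main}(i), since $B$ is singular. $\Box$

\medskip
For the five varieties in the introduction, the coordinate rings are
Cohen--Macaulay \cite{R} and the canonical bundles are multiples of $\cO(1)$. So the
rings are Gorenstein. The values of $(d,i)$ are $(4,2)$, $(7,4)$, $(10,6)$,
$(16,10)$ and $(28,18)$.

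\section{Further remarks}\label{sec:rem}

Lemma~\ref{lem:reg} needs only a lattice as input. Consider a homogeneous formal
Frobenius manifold with reduced discriminant. Givental's $R$-matrix \cite{G2} is
then given by a rational recursion, so it is defined over $K$ and gives a lattice.
Hence all higher genus potentials are power series in flat coordinates. In
particular this holds for the genus-2 G-function, whether or not it vanishes as in
\cite{LW}. The assumption on the discriminant cannot simply be dropped from this
statement. For the Frobenius manifolds $I_2(m)$ with $m\ge4$, the genus-1
G-function already has a logarithmic singularity \cite[Chapter 14]{H}.

The genus-1 G-function also gives a numerical check of Corollary~\ref{cor:leg}. Its
regularity forces the identity
\[
 \sum_j(q_j-\hat c/2)^2=N\hat c/12
\]
for the weights $q_j$ of $Q$ \cite[Chapter 14]{H}. For $(\mathbb{P}^1)^3$, $LG(3,6)$
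and $Gr(3,6)$, the Hilbert functions of $Q$ are $(1,4,1)$, $(1,7,7,1)$ and
$(1,10,20,10,1)$. Both sides equal $1/2$, $2$ and $7$ respectively.

\begin{rem}
Theorem~\ref{thm:main} says nothing about theories whose discriminant is zero or
has a repeated factor. For a pair with reduced discriminant, the proof shows that
it comes from a theory if and only if it has a lattice near each prime of height
two. This is a condition only at singularities of the spectral cover of codimension
two. We do not know whether it always holds.
\end{rem}

\appendix
\vspace{20pt}
\centerline{\bf\Large Appendix}

\section{Pushing forward the graph sum}\label{sec:var}

We prove Lemma~\ref{lem:var}. The new leg carries $y(\psi)$, where $y=Pv$. A stable
graph with $n+1$ legs is obtained from one with $n$ legs in one of three ways. The
new leg is attached to a vertex, or to a new trivalent vertex of genus 0 on a leg,
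or to such a vertex on an edge.

Suppose first that it is attached to an old vertex, and let $\psi_*$ be its
cotangent class. Since $\kappa_k=\pi^*\kappa_k+\psi_*^k$, the expression under the
trace in \eqref{eq:vertex} is the pull-back of the old one times $(y/\zeta)(\psi_*)$.
An insertion $f(\psi)$ at another half-edge equals
\[
 f(\pi^*\psi)+[D]\,\frac{f(\pi^*\psi)-f(0)}{\pi^*\psi},
\]
where $D$ is the divisor on which the two points collide. These divisors are
disjoint. On each of them $\psi_*=0$, so $(y/\zeta)(\psi_*)$ becomes $m$. The
push-forward therefore consists of two kinds of terms.
\begin{itemize}
\item The old vertex with an extra factor $\sum_{k\ge1}(y/\zeta)_k\,\kappa_{k-1}$.
As $\kappa_0=2g-2+n$, this is the variation of $\omega^\zeta$ under
$\dot\zeta=(m\zeta-y)/z$.
\item For each half-edge, the old vertex with $f(z)$ replaced by
$m(f(z)-f(0))/z$.
\end{itemize}
A new trivalent vertex contributes the operator $m$, with the adjacent cotangent
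classes set to zero.

We collect the terms belonging to one leg. Since $P_0^*=P_0^{-1}$, they replace
$P(z)$ by
\[
 m\,\frac{P(z)-P_0}{z}+E(z,0)\,mP_0=\frac{mP(z)-P(z)C}{z}=\dot P(z).
\]
The terms belonging to one edge replace $E(z,z')$ by
\[
 m\,\frac{E(z,z')-E(0,z')}{z}+\frac{E(z,z')-E(z,0)}{z'}\,m+E(z,0)\,m\,E(0,z').
\]
Put $Z=P(z)P(z')^*$ and $W=P(z)CP(z')^*$. Expanding, the last expression equals
\[
 \frac{W}{zz'}-\frac1{z+z'}\Big(\frac{mZ}{z}+\frac{Zm}{z'}\Big).
\]
On the other hand $\dot P(z)P(z')^*=(mZ-W)/z$ and $P(z)\dot P(z')^*=(Zm-W)/z'$. So
this is the variation of $E=(1-Z)/(z+z')$. $\Box$

\section{Lattices on the regular locus}\label{sec:phase}

\begin{lem}\label{lem:phase}
Let $\mathfrak q$ be a prime of $A$ such that $B_{\mathfrak q}$ is regular. Then
there is a lattice over $\cO=A[1/h]$ for some $h\notin\mathfrak q$.
\end{lem}
{\bf Proof}: The module of continuous differentials of $B$ is generated by the
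$dt^a$ and $dp_a$. It is locally free of rank $N$ on the regular locus, where
$\sum dp_a\wedge dt^a=0$. So the tangent spaces at the finitely many primes over
$\mathfrak q$ are Lagrangian subspaces of the $(t,p)$-space. For a general
invertible symmetric complex matrix $c$, they are transverse to $\{t+cp=0\}$. Put
\[
 y=t+cp .
\]
For suitable $h$, the ring $B_\cO$ is regular and the $dy^a$ form a basis of its
differentials. The dual derivations $\pa/\pa y^a$ preserve $B_\cO$, and the matrix
$\pa p/\pa y$ is symmetric.

Let $\varphi$ be a formal primitive of $\sum p_a\,dy^a$. Only its derivatives will
enter the result. Consider the phase
\begin{equation}\label{eq:phase}
 \Phi(y,t)=\varphi(y)-\tfrac12\,(y-t)\cdot c^{-1}(y-t),
\end{equation}
with $y$ and $t$ now independent. Its critical locus is $t=y-cp(y)$. There its
Hessian in $y$ is $-c^{-1}\,\pa t/\pa y$, and its critical value $u$ satisfies
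$\pa_au=p_a$. At a height one prime of $B_\cO$ with ramification index $e$, both
$\det(\pa t/\pa y)$ and $\Delta$ vanish to order $e-1$. So the Hessian determinant
is $w\Delta$ with $w\in B_\cO^\times$.

The formal stationary phase expansion reads
\[
 \int e^{-\Phi/z}\,w^{1/2}f\,dy\ \sim\ (2\pi z)^{N/2}\,e^{-u/z}\,\Delta^{-1/2}\,I(f),
 \qquad I=1+zI_1+z^2I_2+\cdots .
\]
Each $I_k$ is a differential operator. Its coefficients are universal polynomials in
the inverse Hessian and the derivatives of $p$ and $\log w$. So $I$ is an invertible
$\C[[z]]$-linear operator on $\cS$. Put
\[
 \hat p_a=p_a-z\Big(\frac{\pa}{\pa y^a}+\frac1{2w}\frac{\pa w}{\pa y^a}\Big),
 \qquad \hat t=y-c\hat p .
\]
These operators preserve $B_\cO[[z]]$.

Under the integral, integration by parts replaces the amplitude
$(c^{-1}(y-t))_a\,f$ by $\hat p_af$. The operator $-z\,\pa/\pa t^a$ multiplies the
amplitude by $(c^{-1}(y-t))_a$. Therefore
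\[
 t^a\,I(f)=I(\hat t^af),\qquad D_a\,I(f)=I(\hat p_af).
\]
In each order of $z$ these are universal identities among finitely many Taylor
coefficients, so they hold in $B_K$.

It follows that $\cH=I(B_\cO[[z]])$ is stable under the $D_a$ and under polynomials
in $t$. We check that it is stable under every $F\in\cO$. For $f\in B_\cO$, the
coefficient of $z^k$ in $I^{-1}(F\,I(f))$ is a finite sum
$\sum_\alpha b_\alpha\,\pa^\alpha F$, where the $b_\alpha\in B_K$ do not depend on
$F$. Taking for $F$ the monomials in $t$, in order of increasing degree, shows that
$b_\alpha\in B_\cO$. So $F\cH\subset\cH$.

Thus $\cH$ is a $z$-adically complete $\cO[[z]]$-module without $z$-torsion, and
$\cH/z\cH=B_\cO$. It is therefore free on lifts of a basis of $B_\cO$, and so it is
a lattice. $\Box$

\end{document}
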